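\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fF}{\mathfrak{F}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tp}{top}
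\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Quartic Hecke $L$-functions of odd frequency]{Non-vanishing for quartic Hecke $L$-functions of odd frequency: a power of logarithm saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu_{q,\omega}$ be the Hecke character of $\Q(i)$ of frequency $\omega$ attached to the quartic residue symbol $\big(\frac{q}{\cdot}\big)_4$. For every odd $\omega$ we prove that $L(1/2,\nu_{q,\omega})$ vanishes for only $O(X/(\log X)^{1/1000})$ Gaussian integers $q$ of norm at most $X$. The implied constant does not depend on $\omega$. The same bound holds for the sum of the ranks over $\Q(i)$ of the curves $y^2=x^3-qx$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a unitary family of $L$-functions, central zeros are expected to be rare. The method of mollified moments confirms non-vanishing for a fixed proportion of many such families, but it says nothing about the remaining members. Here we bound the whole exceptional set in a family that contains the $L$-functions of the quartic twists
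\[
E^{(q)}: y^2=x^3-qx,\qquad 0\neq q\in\Z[i].
\]
Castillo, de Faveri, and Dunn \cite{CFD} showed that $E^{(q)}(\Q(i))$ is finite for a positive proportion of squarefree $q$. We prove the following.

\begin{theorem}[Sparsity of positive rank]\label{thm:elliptic}
For $X\geq 2$ we have
\[
\sum_{0<N(q)\leq X}\operatorname{rank}E^{(q)}(\Q(i))\ll \frac{X}{(\log X)^{1/1000}}.
\]
For all but $O(X/(\log X)^{1/1000})$ of these $q$, we have $E^{(q)}(\Q(i))\simeq\Z/2\Z$ and the Tate--Shafarevich group of $E^{(q)}_{/\Q(i)}$ is finite.
\end{theorem}

Put $\lambda:=1+i$. For $\omega\in\Z$, let $\nu_{q,\omega}$ be the primitive Hecke character with
\[
\nu_{q,\omega}((a))=\Big(\frac qa\Big)_4\Big(\frac{\overline a}{|a|}\Big)^{\omega}\qquad\text{for } a\equiv 1 \ (\mathrm{mod}\ \lambda^3),\quad (a,q)=1.
\]
When $q\equiv1\ (\mathrm{mod}\ \lambda^7)$, quartic reciprocity shows that this is the character of \cite{CFD}. In the analytic normalization, the $L$-function of $E^{(q)}_{/\Q(i)}$ is $L(s,\nu_{q,1})L(s,\overline{\nu_{q,1}})$. Our main result covers all odd frequencies at once.

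\begin{theorem}[Sparsity of central zeros]\label{thm:main}
There is an absolute constant $C$ such that for every odd $\omega\in\Z$ and every $X\geq2$,
\[
\#\big\{q\in\Z[i] : 0<N(q)\leq X,\ L(1/2,\nu_{q,\omega})=0\big\}\leq \frac{CX}{(\log X)^{1/1000}}.
\]
\end{theorem}

Theorem 1.2 of \cite{CFD} gives an unspecified proportion $c>0$ of non-vanishing among squarefree $q\equiv 1\ (\mathrm{mod}\ \lambda^7)$, once $X>X_0(\omega)$. For odd $\omega$ we may therefore take $c=1-O((\log X)^{-1/1000})$. No relation between $X$ and $\omega$ is needed, so the analytic conductor may be arbitrarily large compared with the size of the family. Summing over $\omega$ gives the following.

\begin{corollary}[Simultaneous non-vanishing]
For all but $O(X/(\log X)^{1/2000})$ of the $q$ with $0<N(q)\le X$, we have $L(1/2,\nu_{q,\omega})\ne0$ for every odd $\omega$ with $|\omega|\leq(\log X)^{1/2000}$.
\end{corollary}

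\begin{remark}
Non-vanishing for $100\%$ of $q$ is expected for even $\omega$ too. We do not prove this. For even $\omega$, including $\omega=0$, the central point is not critical, and we have nothing to add to \cite{CFD}. See Section~\ref{sec:limits}.
\end{remark}

\subsection{Related works}

\subsubsection{Fixed order characters}
Mollified moments give a positive proportion of non-vanishing for quadratic characters, by Soundararajan \cite{Sou}, and for cubic characters, by David, de Faveri, Dunn, and Stucky \cite{DDDS}. After the quartic case \cite{CFD}, Diaconu, Ion, Pa\c{s}ol, and Popa \cite{DIPP} treated characters of any order $r\geq3$ over fields containing the $2r$-th roots of unity. For $r=4$ their proportion is $\frac1{18}-\varepsilon$.

\subsubsection{Twists of elliptic curves}
We bound $2$-adic Selmer groups and then apply the converse theorem of Burungale and Tian \cite{BT}. They used their theorem in this way for the quadratic twists of $y^2=x^3-x$ over $\Q$. The Selmer input there is due to Smith \cite{Sm17,SmI,SmII}, who has since treated quadratic twists of all elliptic curves over $\Q$ \cite{Sm25}. Koymans and Smith \cite{KS} studied cubic twists over $\Q$. Kling and Savoie \cite{KlS} described the $\lambda$-Selmer group of $E^{(q)}$.

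Our strategy is Smith's. In particular, we take from him the use of grids, the summation of Cassels--Tate pairings over a cube of twists, and the expression of that sum by Frobenius elements. Two points are different. First, our pairings are hermitian for a wildly ramified involution, and their diagonal values need a separate reflection principle. Koymans and Pagano \cite{KP} met a related difficulty with self-pairings for the negative Pell equation. Second, we pass from cubes to grids by box norms. This lets the cubes have dimension proportional to $\log\log X$, and is the source of the power of $\log X$.

\subsection{Results on Selmer groups}

Let $K:=\Q(i)$ and $\OO:=\Z_2[i]$, and fix an odd $\omega$. Class field theory provides a character $\rho_q:G_K\to\OO^\times$, unramified outside $2q$, whose value on the arithmetic Frobenius at a prime $\pi\equiv1\ (\mathrm{mod}\ \lambda^3)$ not dividing $q$ is
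\[
\nu_{q,\omega}((\pi))\,|\pi|=\Big(\frac q\pi\Big)_4\overline\pi^{(1+\omega)/2}\pi^{(1-\omega)/2}.
\]
Let $T_q$ be $\OO$ with this action, and put $V_q:=T_q[\frac12]$. For a prime $v$ of $K$, let $Z_v(q)$ be the module of cocycles $G_{K_v}\to T_q$ whose class lies in the Bloch--Kato subspace $H^1_f(K_v,V_q)$. Let $\cZ_j(q)$ be the group of cocycles $G_K\to T_q/\lambda^j$ whose restriction at each $v$ is the reduction of an element of $Z_v(q)$. Define the non-increasing sequence
\[
r_j(q):=\dim_{\F_2}\operatorname{im}\big(\cZ_j(q)\to\cZ_1(q)\big).
\]
The cocycles $G_K\to T_q$ satisfying all the local conditions form a saturated module of rank $1+\dim_{\Q_2(i)}H^1_f(K,V_q)$, where the $1$ accounts for coboundaries. Hence
\begin{equation}\label{eq:rj}
r_j(q)\geq 1+\dim H^1_f(K,V_q)\qquad\text{for all } j\geq1.
\end{equation}

Given $q_0\in\Z[i]$ with $0<N(q_0)\leq\log X$, put
\begin{gather*}
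\cF:=\big\{q_0a : a\equiv1\ (\mathrm{mod}\ \lambda^3)\text{ squarefree},\ (a,q_0)=1,\ N(a)\leq X\big\},\\
\Phi_j:=\sum_{q\in\cF,\ r_j(q)\geq2}2^{3r_j(q)/4}.
\end{gather*}
The next two estimates are uniform in $q_0$ and $\omega$.

\begin{prop}\label{prop:first}
For every $\varepsilon>0$ we have $\sum_{q\in\cF}2^{r_1(q)}\ll_\varepsilon X(\log X)^\varepsilon$.
\end{prop}

\begin{prop}\label{prop:decay}
If $h$ is odd and $3\leq h\leq\frac1{50}\log\log X-2$, then
\[
\Phi_{h+2}\leq\tfrac45\,\Phi_{h-1}+O\big(X(\log X)^{-1/500}\big).
\]
\end{prop}

We prove Proposition~\ref{prop:first} in Section~\ref{sec:first}. Sections~\ref{sec:grids} and \ref{sec:reflection} prepare for Proposition~\ref{prop:decay}, which is proved in Section~\ref{sec:end} together with the two theorems.

\section{Conventions}

Throughout, $X$ is large, $\LL:=\log X$, and $\ell:=\log\log X$. Implied constants are absolute, except that they may depend on an arbitrarily small $\varepsilon>0$. They are ineffective, since we use the Siegel--Walfisz theorem. We write $\EE$ for an average over a finite set.

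An element of $\Z[i]$ is \emph{primary} if it is $1$ modulo $\lambda^3$. We identify an odd prime with its primary generator. The set of primes dividing $2q_0$ is denoted by $\Sigma$. Thus $|\Sigma|=o(\ell)$.

All cochains are continuous, and cocycles satisfy $f(gg')=f(g)+gf(g')$. We write $G_v$ for $G_{K_v}$, and $\chi_a(g):=g(a^{1/4})/a^{1/4}$ for the Kummer character of $a$. Thus $\rho_{qa}=\rho_q\chi_a$. We identify $\F_2$ with the subgroup of order $2$ in $\Q_2/\Z_2$ and in $\Q_2/\Z_2(1)$.

\section{Overview of the argument}

\subsection{Dependence on few primes}
Let $q=q_0\pi_1\cdots\pi_n$. Fox calculus presents $\cZ_h(q)$ as the kernel of a matrix $M_q$ modulo $\lambda^h$. Since $i-1$ is divisible by $\lambda$, this matrix is determined by quantities that each involve at most $h+1$ of the primes $\pi_j$. We call the list of these quantities the \emph{colour} of $q$.

Suppose that $h$ is odd and $r_h(q)\geq2$. A non-trivial kernel vector $w$ has a Cassels--Tate self-pairing $\CT(q,w)$. If it is non-zero, then $r_{h+2}(q)<r_{h-1}(q)$. We want to show that this happens for at least about half of the $q$ of each colour.

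\subsection{Cubes}
Vary $m=h+2$ of the primes, with two choices for each, while keeping the colour fixed. We show that the alternating sum of $\CT(q,w)$ over this cube is the sum of a symbol $[\pi_1,\dots,\pi_m]$ that involves neither $\omega$ nor the other primes. On a colour class, the pairing and the symbol therefore have the same box norm. The Chebotarev theorem makes this norm small.

The main algebraic difficulty is that the self-pairing behaves like a diagonal entry of a hermitian matrix over $\OO$. Such an entry is real, so its digit at $\lambda^h$ vanishes, and we must compute the next digit. We do so with a theta group.

\subsection{Context and limitations}\label{sec:limits}
We have not optimized the exponent $1/1000$. However, the method needs $q$ to have many prime factors, and it is silent on the $\asymp X/\log X$ prime values of $q$. It therefore cannot save more than a power of $\log X$. For even $\omega$, the character $\nu_{q,\omega}N^{1/2}$ is not algebraic, so there is no analogue of $\rho_q$.

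\section{Preliminaries}

\subsection{The converse theorem}

\begin{theorem}[{\cite[Theorem 3.1]{BT}}]\label{thm:BT}
Let $f\in S_\kappa(\Gamma_1(N))$ be a CM newform of even weight $\kappa$, let $p$ be any prime, and let $V(f)$ be the Galois representation of $f$ at a prime above $p$. If $H^1_f(\Q,V(f)(\kappa/2))=0$, then $L(\kappa/2,f)\neq0$.
\end{theorem}

The character $\nu_{q,\omega}N^{|\omega|/2}$ gives a CM newform $f$ of weight $\kappa=|\omega|+1$, with coefficients in $K$, such that $L(\kappa/2,f)=L(1/2,\nu_{q,\omega})$. Over $\Q_2(i)$, the representation $V(f)(\kappa/2)$ is induced from $\overline{\rho_q}$. The characters $\rho_q$ and $\overline{\rho_q}$ define isomorphic representations over $\Q_2$. By Shapiro's lemma and Theorem~\ref{thm:BT},
\begin{equation}\label{eq:converse}
H^1_f(K,V_q)=0\quad\Longrightarrow\quad L(1/2,\nu_{q,\omega})\neq0.
\end{equation}

\subsection{Local conditions}
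Let $D_v$ be the maximal pro-$2$ quotient of $G_v$. Since $\OO\rtimes\OO^\times$ is a pro-$2$ group, every cocycle $G_v\to T_q$ factors through $D_v$. For an odd prime $\pi$, the group $D_\pi$ has an inertia generator $\tau_\pi$ and a Frobenius lift $\sigma_\pi$ as generators, with the single relation
\begin{equation}\label{eq:tame}
\sigma_\pi\tau_\pi\sigma_\pi^{-1}=\tau_\pi^{N(\pi)}.
\end{equation}
We normalize $\chi_\pi(\tau_\pi)=i$. Define the cocycle $c_q:=(\rho_q-1)/(i-1)$. It takes values in $T_q$ and is a coboundary in $V_q$.

Put $\tr(u+u'i):=u+u'$ for $u,u'\in\Q_2$. Since $\rho_q\overline{\rho_q}$ is the cyclotomic character, $(y,y')\mapsto\tr(y\overline{y'})$ is an equivariant pairing $T_q\times T_q\to\Z_2(1)$.

\begin{lemma}\label{lem:local}
\textup{(i)} For this pairing, $\inv_v(z\cup z')=0$ for all $z,z'\in Z_v(q)$.

\textup{(ii)} If $\pi\nmid2q$, then $Z_\pi(q)$ consists of the cocycles vanishing on $\tau_\pi$.

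\textup{(iii)} If an odd prime $\pi$ divides $q$ exactly once, then $Z_\pi(q)=\OO c_q$ and $c_q(\tau_\pi)=1$.
\end{lemma}

\begin{proof}
The pairing identifies $V_q$ with $V_q^*(1)$, and $V_q$ is de Rham at $\lambda$. So (i) is the orthogonality of $H^1_f(K_v,V_q)$ and $H^1_f(K_v,V_q^*(1))$ \cite[Proposition 3.8]{BK}. Part (ii) follows from the definition of $H^1_f$. In (iii) we have $\rho_q(\tau_\pi)=i$ and $N(\pi)\equiv1\ (\mathrm{mod}\ 4)$. Applying a cocycle $z$ to \eqref{eq:tame} gives $(i-1)z(\sigma_\pi)=(\rho_q(\sigma_\pi)-1)z(\tau_\pi)$. Hence $z=z(\tau_\pi)c_q$.
\end{proof}

\subsection{Presentations and Fox derivatives}\label{sec:fox}
We use the analogy between Galois groups and link groups; see \cite{Koch,Mor}. Let $S$ be a finite set of primes containing $\lambda$. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$, and let $\Gamma$ be its maximal pro-$2$ quotient.

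By Kummer theory we may choose $\gamma_1,\gamma_2\in\Gamma$ on which $(\chi_i,\chi_\lambda)$ equals $(i,1)$ and $(1,i)$ respectively, and on which $\chi_\pi=1$ for all odd $\pi\in S$. Choose a place above each $v\in S$, which gives a map $D_v\to\Gamma$. The classes of $i$, $\lambda$, and the odd $\pi\in S$ form a basis of $H^1(\Gamma,\F_2)$. Therefore
\[
\cA:=\{\gamma_1,\gamma_2\}\cup\{\tau_\pi:\pi\in S\text{ odd}\}
\]
is a minimal generating set of $\Gamma$. Let $\fF$ be the free pro-$2$ group on $\cA$.

Let $\fF_v$ be the free pro-$2$ group on a minimal generating set of $D_v$. This set is $\{\tau_v,\sigma_v\}$ for odd $v$, and has four elements for $v=\lambda$. Lift $D_v\to\Gamma$ to a map $\fF_v\to\fF$, sending $\tau_v$ to $\tau_v$ when $v$ is odd. We call all these choices a \emph{marking}, and use the same letter for an element of $\fF_v$ and its image in $\fF$.

\begin{lemma}\label{lem:pres}
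Let $f$ be a cocycle on $\fF$ with values in a pro-$2$ $\Gamma$-module. If its pullback to $\fF_v$ factors through $D_v$ for all $v\in S$, then $f$ factors through $\Gamma$.
\end{lemma}

\begin{proof}
The maps $H^2(\Gamma,\F_2)\to H^2(G_S,\F_2)\to\bigoplus_{v\in S}H^2(G_v,\F_2)$ are injective, the second because $K$ has class number one and no real place. Dually, the kernel of $\fF\to\Gamma$ is normally generated by the local relations \cite[Chapters 6 and 11]{Koch}. On that kernel $f$ is an equivariant homomorphism, so it vanishes there.
\end{proof}

Let $\alpha\in\cA$ act on the commutative ring $\Z_2[[Y_\beta:\beta\in\cA]]$ by multiplication by $1+Y_\alpha$. The \emph{Fox derivative} $\partial_\alpha$ is the cocycle from $\fF$ to this ring that is $1$ on $\alpha$ and $0$ on the other generators. A cocycle on $\fF$ may be prescribed freely on $\cA$, and is determined by those values. So every cocycle $\varphi$ for a character $\rho$ satisfies
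\begin{equation}\label{eq:fox}
\varphi(g)=\sum_{\alpha\in\cA}\varphi(\alpha)\,(\partial_\alpha g)\big|_{Y_\beta=\rho(\beta)-1}.
\end{equation}
We abbreviate $\partial_{\tau_\pi}$ and $Y_{\tau_\pi}$ to $\partial_\pi$ and $Y_\pi$.

\subsection{The Cassels--Tate functional}
The next construction is the cochain form of the Cassels--Tate pairing \cite{Fla,MS}, viewed as a function of the bilinear form.

Let $M$ be a pro-$2$ $G_S$-module and $I$ an open submodule. A \emph{datum} for $(M,I)$ consists of a cochain $F:G_S\to M$ and cocycles $f_v:G_v\to M$ for $v\in S$, such that $dF$ and all $a_v:=F-f_v$ take values in $I$.

Let $b:M\times M\to\Q_2/\Z_2(1)$ be continuous, bilinear, equivariant, and zero on $I\times I$. Then $F\cup_b dF$ is a $3$-cocycle. Since $G_S$ has $2$-cohomological dimension at most $2$ \cite[Proposition 8.3.18]{NSW}, it equals $d\epsilon$ for some $2$-cochain $\epsilon$. Each $\epsilon+f_v\cup_ba_v$ is a cocycle on $G_v$, and we set
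\[
J(b):=\sum_{v\in S}\inv_v(\epsilon+f_v\cup_b a_v)\in\Q_2/\Z_2.
\]
By global reciprocity, $J(b)$ does not depend on $\epsilon$. It is therefore additive in $b$.

The following is a case of the theta group argument of Poonen--Stoll \cite{PS} and Morgan--Smith \cite{MS}.

\begin{lemma}\label{lem:theta}
Let $1\to\F_2\to\Theta\to M\to1$ be a central extension of groups with $G_S$-action, with commutator pairing $e$. Suppose that there is an equivariant homomorphism $s:I\to\Theta$ lifting the inclusion, and that each $f_v$ lifts to a cocycle $\widehat f_v:G_v\to\Theta$. Then $J(e)=0$.
\end{lemma}

\begin{proof}
Lift $F$ to $\widehat F:G_S\to\Theta$, and define a central cochain $\epsilon$ by
\[
\widehat F(g)\cdot g\widehat F(g')=\epsilon(g,g')\,s(dF(g,g'))\,\widehat F(gg').
\]
Expand $\widehat F(g)\cdot g\widehat F(g')\cdot gg'\widehat F(g'')$ in both ways. One expansion requires moving $s(g\,dF(g',g''))$ past $\widehat F(g)$, and comparison gives $d\epsilon=F\cup_edF$. On $G_v$ write $\widehat F=\eta_v\,s(a_v)\widehat f_v$ with $\eta_v$ central. Substitution gives $\epsilon=d\eta_v+f_v\cup_ea_v$. So every local term of $J(e)$ vanishes.
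\end{proof}

From now on $h\geq3$ is odd, and
\[
m:=h+2=2k+1.
\]
Suppose that $S$ contains the primes dividing $q$. Define $b_q(y,y'):=2^{-k-1}\tr(y\overline{y'})$ on $T_q$, with values in $\Q_2/\Z_2(1)$. Since $\tr(\lambda\OO)=2\Z_2$, we have
\begin{equation}\label{eq:bq}
b_q(\lambda^jT_q,\lambda^{j'}T_q)=0\qquad\text{if } j+j'\geq m.
\end{equation}
Given $z\in\cZ_h(q)$, take a cochain $F:G_S\to T_q$ lifting $z$, and take $f_v\in Z_v(q)$ lifting its restrictions. This is a datum for $(T_q,\lambda^hT_q)$. Put $\CT(q,z):=J(b_q)$.

\begin{lemma}\label{lem:CT}
The value $\CT(q,z)$ does not depend on $F$ or on the $f_v$. It vanishes if $z$ is congruent modulo $\lambda^2$ to an element of $\cZ_m(q)$.
\end{lemma}

\begin{proof}
If an $I$-valued cochain $u$ is added to $F$, we may replace $\epsilon$ by $\epsilon-F\cup u$. The local terms are unchanged, because $F\cup u=f_v\cup u$. Replacing $f_v$ by $f_v'$ adds $\inv_v(f_v\cup(f_v-f_v'))$, which is zero by Lemma~\ref{lem:local}(i).

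Now let $z'\in\cZ_m(q)$ be congruent to $z$ modulo $\lambda^2$. By \eqref{eq:bq} we have $F\cup dF=z'\cup dF$ and $f_v\cup a_v=z'\cup a_v$. We may thus take $\epsilon=-z'\cup F$. The local terms become $-\inv_v(z'\cup f_v)$, and these vanish by Lemma~\ref{lem:local}(i).
\end{proof}

\subsection{Box norms}
Let $u$ be a complex function on a product $\cC_1\times\dots\times\cC_m$ of finite sets. Its box norm is defined by
\[
\|u\|_\square^{2^m}:=\mathop{\EE}_{\pi^0,\pi^1}\prod_{x\in\{0,1\}^m}\mathsf c^{|x|}u(\pi_1^{x_1},\dots,\pi_m^{x_m}),
\]
where $\mathsf c$ is complex conjugation and $|x|=\sum x_j$. A \emph{cylinder product} is a product $U$ of functions bounded by $1$, each of which is independent of some coordinate. Applying Cauchy--Schwarz $m$ times gives the standard inequality $|\EE\, uU|\leq\|u\|_\square$ \cite{BNS,Gow}. If $|u|\le1$, then also
\begin{equation}\label{eq:box}
\|uU\|_\square^{2^m}\leq\|u\|_\square.
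\end{equation}
Indeed, for fixed $\pi^1$, the product defining the left side is $u(\pi^0)$ times a cylinder product in $\pi^0$.

\subsection{Multiplicative estimates}
In this subsection and in Section~\ref{sec:first}, summation variables in $\Z[i]$ are primary and squarefree. If $f$ is multiplicative with $0\leq f(\pi)\leq2$, then \cite[Theorem 01]{HT} gives
\begin{equation}\label{eq:mean}
\sum_{N(a)\leq Y}f(a)\ll\frac Y{\log Y}\exp\Big(\sum_{N(\pi)\leq Y}\frac{f(\pi)}{N(\pi)}\Big)\qquad(Y\geq2).
\end{equation}
Put $U_1:=\LL^{40}$ and $U_2:=\exp(\LL^{1/8})$.

\begin{lemma}\label{lem:osc}
Let $Y\leq X$.

\textup{(i)} If $|\alpha_a|,|\beta_b|\leq1$ are supported on elements of norm exceeding $U_1$, then
\[
\sum_{N(ab)\leq Y}\alpha_a\beta_b\Big(\frac ab\Big)_2\ll Y\LL^{-5}.
\]

\textup{(ii)} Let $f$ be multiplicative, with $f(\pi)=0$ for $N(\pi)$ in some interval and $f(\pi)=\frac12$ otherwise. Let $\xi$ be a non-principal quadratic Hecke character with modulus of norm at most $\LL^{42}$, and let $0<N(r)\leq X^2$. Then
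\[
\sum_{U_2<N(a)\leq Y,\ (a,r)=1}f(a)\xi(a)\ll Y\LL^{-5}.
\]
\end{lemma}

\begin{proof}
For (i), decompose dyadically and separate the variables by Perron's formula, at a cost $O(\LL^3)$. The symbol is symmetric on primary elements. It thus suffices to bound a bilinear form over $N(a)\asymp A$ and $N(b)\asymp B$, with $A\geq B$, by $O(AB^{3/4})$. If $A\leq B^{10}$, the quadratic large sieve \cite{GL} gives the sufficient bound $(AB)^{1/2+\varepsilon}(A+B)^{1/2}$. If $A>B^{10}$, apply Cauchy--Schwarz and extend $a$ to all Gaussian integers in a disc. A non-principal character modulo $bb'$ sums to $O(B^2A^{1/2})$ over that disc. So the square of the form is $\ll A(AB+B^4A^{1/2})\ll A^2B$.

For (ii), Rankin's trick removes the $a$ whose prime factors all have norm at most $\exp(\LL^{1/16})$. Write each remaining $a$ as $a'\pi$, with $\pi$ of largest norm. For fixed $a'$, the prime $\pi$ runs over at most two intervals of norms, with $O(\LL)$ exceptions. The Siegel--Walfisz theorem for $K$ bounds the sum over $\pi$ by $O(Y\LL^{-6}/N(a'))$. Now sum over $a'$.
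\end{proof}

\section{The first layer}\label{sec:first}

The elements of $\cZ_1(q)$ are quadratic characters of $G_K$. Call such an element \emph{non-trivial} if it differs from $0$ and from the reduction of $c_q$. We count these by the method of Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}. Proposition~\ref{prop:first} follows from the case $\cP=\varnothing$ of the next lemma.

\begin{lemma}\label{lem:first}
Let $\cP$ be the set of primes with norm in a given, possibly empty, subinterval of $[1,X]$. The number of pairs $(q,z)$, with $q\in\cF$ and $z\in\cZ_1(q)$ non-trivial and unramified at every prime of $\cP$, is
\[
\ll X\LL^{\varepsilon}\Big(\exp\Big(-\frac12\sum_{\pi\in\cP}\frac1{N(\pi)}\Big)+\LL^{-1/4}\Big).
\]
\end{lemma}

\begin{proof}
There are $O(\LL^\varepsilon)$ classes of $\Sigma$-units modulo squares, and each has an integral representative of norm at most $2\LL$. By Kummer theory, $z$ corresponds to $ua$, where $u$ is such a class and $q=q_0ab$. The reduction of $c_q$ corresponds to $u_0ab$, for a class $u_0$ depending only on $q_0$ and $\omega$. Fix $u$ and let $u'$ be the class of $uu_0$. By Lemma~\ref{lem:local}(iii), $ua$ is a square modulo $b$ and $u'b$ is a square modulo $a$.

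If $a=1$, then $u$ is not a square, and every prime of $b$ splits in $K(\sqrt u)$. By \eqref{eq:mean} and Siegel--Walfisz, there are $O(X\LL^{-1/3})$ such $b$. The case $b=1$ is the same.

Let $f_2$ be multiplicative with $f_2(\pi)=\frac12$. Define $f_1$ in the same way, except that $f_1(\pi)=0$ on $\cP$. We detect the conditions above with quadratic symbols and apply reciprocity. The number of remaining pairs is at most
\[
\sum_{\substack{N(a_1a_2b_1b_2)\leq X\\ a_1a_2\neq1,\ b_1b_2\neq1}}f_1(a_1a_2)f_2(b_1b_2)\Big(\frac{ua_2}{b_1}\Big)_2\Big(\frac{u'b_2}{a_1}\Big)_2,
\]
where the four variables are coprime to each other and to $q_0$.

Consider the two pairs $\{a_2,b_1\}$ and $\{a_1,b_2\}$. Call a pair \emph{oscillating} if both norms exceed $U_1$, or if one lies in $(1,U_1]$ and the other exceeds $U_2$. If some pair oscillates, the conditions $a_1a_2\ne1$ and $b_1b_2\neq1$ are automatic. Take first the terms where the first pair oscillates, and then those where only the second does. Lemma~\ref{lem:osc} and trivial summation over the other variables bound both contributions by $O(X\LL^{-2})$.

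We bound the other terms in absolute value. In them, each pair either contains $1$ or has both norms at most $U_2$. If some pair has both norms at most $U_2$, then \eqref{eq:mean} gives a contribution
\[
\ll X\LL^{-1/2}(\log U_2)^2+U_2^4\ll X\LL^{-1/4}.
\]
If both pairs contain $1$, then $a_1=b_1=1$ or $a_2=b_2=1$. The convolution $f_1*f_2$ equals $\frac12$ on $\cP$ and $1$ on the other primes, so \eqref{eq:mean} gives the required bound.
\end{proof}

\section{Grids and governing symbols}\label{sec:grids}

From now on we assume that $m\leq\ell/50$. In particular $2^m\leq\LL^{0.014}$.

\subsection{Reduction to grids}
Partition the primes outside $\Sigma$ into \emph{cells}, as follows. Put $y_j:=\exp(\LL^{1/4})(1+\LL^{-1})^j$. Each prime of norm at most $y_0$ is a cell by itself. For $j\geq 0$, the primes with norm in $(y_j,y_{j+1}]$ form a cell. We call this cell, and its primes, \emph{small} if $y_{j+1}\leq\exp(\LL^{1/3})$, and \emph{large} if $y_j\geq\exp(\LL^{2/3})$.

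By the prime ideal theorem, such a cell has $\gg y_j\LL^{-2}$ elements when $y_j\le X$. The sum of $1/N(\pi)$ is $\ell/12+O(1)$ over the small primes, and $\ell/3+O(1)$ over the large primes of norm at most $X$.

A \emph{grid} is a product $\cX=\cC_1\times\dots\times\cC_n$ of distinct cells. We identify $(\pi_1,\dots,\pi_n)\in\cX$ with $q_0\pi_1\cdots\pi_n$, so that different sets of cells give disjoint grids. A grid is \emph{admissible} if it lies in $\cF$, if $n\leq2\ell$, and if at least $\ell/25$ of its cells are small. Call $q$ \emph{spread} if each non-trivial element of $\cZ_1(q)$ ramifies at some small prime and at some large prime.

\begin{lemma}\label{lem:typical}
All but $O(X\LL^{-1/100})$ elements of $\cF$ are spread and lie in an admissible grid.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:first}, at most $O(X\LL^{-1/24+\varepsilon})$ elements are not spread. By \eqref{eq:mean} with $f(\pi)=2$, at most $O(X\LL\,2^{-2\ell})$ have more than $2\ell$ prime factors outside $\Sigma$. Taking $f(\pi)=\frac12$ on small primes and $1$ elsewhere shows that at most $O(X2^{\ell/25}\LL^{-1/24})$ have fewer than $\ell/25$ small prime factors.

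Each cell with more than one element has $\sum 1/N(\pi)\ll\LL^{-1}$. So $O(X\ell/\LL)$ elements have two primes in one cell. Finally, suppose that $q\in\cF$ lies in a grid with $n\leq2\ell$ that is not contained in $\cF$. Then $N(q/q_0)\geq X(1+\LL^{-1})^{-2\ell}$, which holds for $O(X\ell/\LL)$ elements. All these bounds are $O(X\LL^{-1/100})$.
\end{proof}

\subsection{Colours}
Fix an admissible grid $\cX$. Let $S$ be the union of $\Sigma$ and the cells of $\cX$, and choose a marking. For $q=(\pi_1,\dots,\pi_n)$ define two lists of elements of $\fF$.
\begin{itemize}
\item $\cA(q)$ consists of $\gamma_1$, $\gamma_2$, the $\tau_\pi$ for odd $\pi\in\Sigma$, and $\tau_{\pi_1},\dots,\tau_{\pi_n}$. Its length is $d:=n+|\Sigma|+1$.
\item $\cG(q)$ consists of the generators of $\fF_v$ for $v\in\Sigma$, and $\sigma_{\pi_1},\dots,\sigma_{\pi_n}$.
\end{itemize}
Lists for different $q$ are compared position by position. The values of $\rho_q$ on $\cA(q)$ are the same for all $q\in\cX$, and $\rho_q=1$ on the rest of $\cA$.

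The \emph{colour} of $q$ is the following array. For each $g\in\cG(q)$, each $\alpha\in\cA(q)$, and each monomial of degree less than $h$ in the $Y_\beta$ with $\beta\in\cA(q)$, it records the coefficient of that monomial in $\partial_\alpha g$ modulo $2^h$. Each entry depends on at most $h+1=m-1$ of the primes $\pi_j$. Since $d+h\leq3\ell$, the number of monomials is at most
\[
\binom{d+h}h\leq(150\mathrm{e})^{\ell/50}\leq\LL^{0.121}.
\]
So there are at most $\exp(\LL^{1/8})$ colours.

For $w\in\OO^d$, let $\varphi_{q,w}:\fF\to T_q$ be the cocycle with values $w$ on $\cA(q)$ and $0$ on the rest of $\cA$. Write $w_j$ for its value on $\tau_{\pi_j}$. We have $c_q=\varphi_{q,w^c}$ for a vector $w^c$ that is independent of $q$ and has all $w^c_j=1$.

\begin{lemma}\label{lem:colour}
\textup{(i)} For $g\in\cG(q)$ and fixed $w$, the colour of $q$ determines each $\chi_{\pi_j}(g)$, and determines $\varphi_{q,w}(g)$ modulo $\lambda^h$.

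\textup{(ii)} There is a matrix $M_q$ over $\OO$ such that, for each $j$, the map $w\mapsto\varphi_{q,w}$ identifies the kernel of $M_q$ on $(\OO/\lambda^j)^d$ with $\cZ_j(q)$. The colour determines $M_q$ modulo $\lambda^h$.

\textup{(iii)} If $r_{h-1}(q)=r_{h+2}(q)$, then $\CT(q,z)=0$ for all $z\in\cZ_h(q)$.
\end{lemma}

\begin{proof}
The value $\chi_\pi(g)$ is $i$ raised to the constant term of $\partial_\pi g$. This and \eqref{eq:fox} give (i), since $\rho_q-1$ takes values in $\lambda\OO$.

For $v\in\Sigma$, evaluation on the $d_v$ generators of $\fF_v$ identifies $Z_v(q)$ with a saturated submodule of $\OO^{d_v}$. By (i), the colour determines $\rho_q|_{G_v}$, and hence this submodule. Define a map of free modules
\[
M_q:\OO^d\longrightarrow\bigoplus_{v\in\Sigma}\OO^{d_v}/Z_v(q)\ \oplus\ \OO^n.
\]
Its component at $v$ evaluates $\varphi_{q,w}$ on the generators of $\fF_v$. Its last $n$ components are $\varphi_{q,w}(\sigma_{\pi_j})-w_jc_q(\sigma_{\pi_j})$. Then (ii) follows from (i) and Lemmas~\ref{lem:local} and \ref{lem:pres}.

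Put $M_q$ in Smith normal form, with exponents $a_1,\dots,a_d\in\Z_{\geq0}\cup\{\infty\}$. Then $r_j(q)$ counts the exponents that are at least $j$. Under the hypothesis of (iii), every exponent is at most $h-2$ or at least $m$. The coordinates of $z$ with exponent at most $h-2$ are divisible by $\lambda^2$. Replacing them by zero and lifting the others gives an element of $\cZ_m(q)$. Now apply Lemma~\ref{lem:CT}.
\end{proof}

When $M_qw\equiv0\ (\mathrm{mod}\ \lambda^h)$, we write $\CT(q,w)$ for the value at the corresponding element of $\cZ_h(q)$.

\subsection{Governing symbols}
For distinct odd primes $\pi_1,\dots,\pi_m\in S$, define
\[
[\pi_1,\dots,\pi_m]:=\text{the coefficient of } Y_{\pi_3}\cdots Y_{\pi_m}\text{ in }\partial_{\pi_2}\sigma_{\pi_1},\text{ modulo }2.
\]
Let $\Lambda:=\F_2[t_3,\dots,t_m]/(t_3^2,\dots,t_m^2)$. In this ring, and in similar rings below, $\tp$ denotes the coefficient of the product of all the variables.

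Suppose that we are given distinct primes $\pi_j^0,\pi_j^1$ for $2\leq j\leq m$. For $j\geq3$ let $\tau_{\pi_j^0}$ and $\tau_{\pi_j^1}$ act on $\Lambda$ by $1+t_j$, and let the other generators act trivially. Let $\psi:\fF\to\Lambda$ be the cocycle that is $1$ on $\tau_{\pi_2^0}$ and $\tau_{\pi_2^1}$, and $0$ on the other generators. It plays the role of Smith's governing expansion. As in \eqref{eq:fox},
\begin{equation}\label{eq:psi}
\tp\psi(\sigma_{\pi_1})=\sum_{x_2,\dots,x_m\in\{0,1\}}[\pi_1,\pi_2^{x_2},\dots,\pi_m^{x_m}].
\end{equation}

\begin{lemma}\label{lem:gov}
The marking can be chosen with the following property. On every product of a large cell and $m-1$ distinct small cells of $\cX$, with the large cell first, the function $u:=(-1)^{[\pi_1,\dots,\pi_m]}$ satisfies $\|u\|_\square^{2^m}\leq\exp(-\frac12\LL^{1/4})$.
\end{lemma}

\begin{proof}
\emph{A random marking.} Fix $\gamma_1$, $\gamma_2$, and the places and inertia generators at the primes that are not large. Let $\fF'\to\Gamma'$ be the presentation for $S$ with the large primes removed, and let $\mathfrak R'$ be its kernel. The symbols in question depend only on the images $\sigma'_\pi\in\fF'$ of the $\sigma_\pi$ with $\pi$ large.

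For any choices at the large primes, the kernel of $\fF\to\fF'$ maps onto the kernel of $\Gamma\to\Gamma'$. Indeed, both are normally generated by the $\tau_\pi$ with $\pi$ large. We can therefore arrange for $\sigma'_\pi$ to be any lift of any element in the Frobenius class of $\pi$ in $\Gamma'$. Start from one lift, conjugate it by a Haar-random element of $\fF'$, and multiply by a Haar-random element of $\mathfrak R'$. Do this independently for each large $\pi$.

\emph{Reduction to non-linear characters.} Fix distinct small primes $\pi_j^0,\pi_j^1$ for $2\leq j\leq m$. The cocycle $\psi$ and the action on $\Lambda$ define a homomorphism $\theta:\fF'\to\Lambda\rtimes\Lambda^\times$. Let $G:=\theta(\fF')/\theta(\mathfrak R')$. This is the Galois group of an extension of $K$ unramified outside $\lambda$ and the chosen small primes. It has exponent dividing $4$, order at most $2^{2^m}$, and an abelian subgroup of index at most $2^{m-2}$.

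The expected value of $(-1)^{\tp\psi(\sigma'_\pi)}$ is $H(\Frob_\pi)$, for a class function $H$ on $G$ with $|H|\leq1$. The element $\zeta:=(t_3\cdots t_m,1)$ is central, and it is the image of the iterated commutator
\[
[\tau_{\pi_3^0},[\dots,[\tau_{\pi_m^0},\tau_{\pi_2^0}]\dots]].
\]
Multiplication by $\zeta$ changes $\tp\psi$ by $1$, so $H(\zeta g)=-H(g)$. Hence $H$ is orthogonal to all linear characters. It is a combination, with coefficients bounded by $1$, of at most $|G|$ irreducible characters $\chi$ of degree greater than $1$.

\emph{A zero-free region.} Since $G$ is a $2$-group, such a $\chi$ is induced from a linear character $\xi$ of a proper subgroup $G_1$, of index $\chi(1)\leq2^{m-2}$. Choose $g\notin G_1$ normalizing $G_1$. Irreducibility gives $\xi^g\neq\xi$, while $L(s,\xi^g)=L(s,\xi)=L(s,\chi)$ is an entire Hecke $L$-function.

Let $K_1$ be the fixed field of $\ker\xi\cap\ker\xi^g$. It is abelian of degree at most $16$ over the fixed field of $G_1$. So its degree $n_1$ over $\Q$ is at most $2^{m+3}$, and $\zeta_{K_1}(s)/L(s,\chi)^2$ is holomorphic away from $s=1$. If $P$ is the set of rational primes ramified in $K_1$, then \cite[\S1]{Ser} gives
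\[
\log|d_{K_1}|\leq n_1\sum_{p\in P}\log p+n_1|P|\log n_1\ll\LL^{0.35}.
\]
By \cite[Lemma 2.3]{LMO}, there is an absolute $c>0$ such that $\zeta_{K_1}$ has at most one zero, counted with multiplicity, in the region
\[
\operatorname{Re}s>1-\frac{c}{\log|d_{K_1}|+n_1\log(|\operatorname{Im}s|+2)}.
\]
Therefore $L(s,\chi)$ has no zero there. (This way of excluding exceptional zeros goes back to Stark \cite{Sta}.) The explicit formula \cite[Chapter 5]{IK}, truncated at height $\exp(\LL^{0.3})$, now gives
\[
\sum_{N(\pi)\leq y}\chi(\Frob_\pi)\ll y\,\LL^{O(1)}\exp(-\LL^{0.3})\qquad\text{for }\exp(\LL^{2/3})\leq y\leq2X.
\]
So the average of $H(\Frob_\pi)$ over a large cell is $O(\exp(-\LL^{1/4}))$.

\emph{Conclusion.} By \eqref{eq:psi}, $\|u\|_\square^{2^m}$ is the average of $|\EE_{\pi}(-1)^{\tp\psi(\sigma'_\pi)}|^2$ over the choices of small primes, apart from the choices with $\pi_j^0=\pi_j^1$ for some $j$. Those form a proportion $O(\LL^3\exp(-\LL^{1/4}))$. For any other choice, independence bounds the expected value of the square by $|\EE_\pi H(\Frob_\pi)|^2$ plus the reciprocal of the size of the large cell. Thus $\|u\|_\square^{2^m}$ has expected value $O(\LL^3\exp(-\LL^{1/4}))$. Summing over the at most $(2\ell)^m$ tuples of cells proves the lemma.
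\end{proof}

\section{The reflection principle}\label{sec:reflection}

Keep the marked grid $\cX$, with its cells in any order. Choose distinct $\pi_j^0,\pi_j^1\in\cC_j$ for $j\leq m$, and choose $\pi_j\in\cC_j$ for $j>m$. For $x\in\{0,1\}^m$ put
\[
q(x):=q_0\,\pi_1^{x_1}\cdots\pi_m^{x_m}\,\pi_{m+1}\cdots\pi_n,
\]
where the superscripts are labels.

\begin{prop}\label{prop:reflection}
Suppose that all the $q(x)$ have the same colour. Let $w\in\OO^d$ satisfy $M_{q(x)}w\equiv0\ (\mathrm{mod}\ \lambda^h)$, with $w_1,w_2\in\OO^\times$ and $w_3,\dots,w_m\in\lambda\OO$. Then in $\Q_2/\Z_2$ we have
\[
\sum_x(-1)^{m-|x|}\CT(q(x),w)=\frac12\sum_x[\pi_1^{x_1},\dots,\pi_m^{x_m}].
\]
\end{prop}

The proof occupies this section. We express the left side as $J(b)$ for a single datum, and write $b=e+b_0$. Lemma~\ref{lem:theta} will give $J(e)=0$, and $J(b_0)$ will be the right side.

\subsection{Modules}
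Let $A$ be the ring of $\OO$-valued functions on $\{0,1\}^m$. The squarefree monomials in the coordinates $x_j$ form an $\OO$-basis. For $\mathcal J\subset\{1,\dots,m\}$ put $R_{\mathcal J}:=\OO[\lambda x_j:j\in \mathcal J]$, and write $R$ when $\mathcal J$ is the full set. Then
\[
R_{\mathcal J}/\lambda R_{\mathcal J}=\F_2[t_j:j\in \mathcal J]/(t_j^2),
\]
where $t_j$ is the class of $\lambda x_j$. Complex conjugation preserves $R_{\mathcal J}$ and is trivial on this quotient.

The group $\Gamma$ acts on $A$ through $\rho:=(\rho_{q(x)})_x$. With $\chi_j:=\chi_{\pi_j^1}/\chi_{\pi_j^0}$, we have
\begin{equation}\label{eq:rho}
\rho=\rho_{q(0)}\prod_{j=1}^m\big(1+(\chi_j-1)x_j\big)\in R^\times.
\end{equation}
The $j$-th factor reduces to $(1+t_j)^{\kappa_j}$, where $\kappa_j:\Gamma\to\F_2$ is defined by $\chi_j^2=(-1)^{\kappa_j}$.

For $l\in\{1,2\}$, the ring $P_l:=R+x_lR$ consists of the functions whose restrictions to both faces $x_l=0$ and $x_l=1$ lie in $R_{\{j\ne l\}}$. For $y\in P_l$, write $y^{(0)}$ and $y^{(1)}$ for these restrictions modulo $\lambda R_{\{j\neq l\}}$. Define the $\Gamma$-modules
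\begin{gather*}
M:=P_1\oplus P_2,\qquad I_0:=M\cap(\lambda^hA)^{\oplus 2},\\
I_1:=\{(r,-r):r\in R\},\qquad I:=I_0+I_1.
\end{gather*}
For $y=(y_1,y_2)\in M$, let $\Psi_l(y)\in\Lambda$ be the image of $y_l^{(0)}+y_l^{(1)}$ under $t_{3-l}\mapsto0$. The map $\Psi_l$ is equivariant, and it vanishes when $y_l\in R$. Expanding in monomials gives two further facts.
\begin{itemize}
\item[(F1)] If $y\in I_0$, then $y_l^{(0)}$ and $y_l^{(1)}$ involve only monomials of degree at least $h$.
\item[(F2)] If $y_l$ vanishes on a face $x_j=0$ or $x_j=1$ with $j\neq l$, then $t_j$ divides $y_l^{(0)}$ and $y_l^{(1)}$.
\end{itemize}

\subsection{Pairings}
Let $\Delta(y):=\sum_x(-1)^{m-|x|}y(x)$, which is the coefficient of $x_1\cdots x_m$ in $y\in A$. Then
\[
\Delta(R)\subset\lambda^m\OO,\qquad\Delta(P_l)\subset\lambda^{m-1}\OO=2^k\OO,\qquad\Delta(P_1P_2)\subset\lambda^{m-2}\OO.
\]
An element of $\lambda^{-1}\OO$ has the form $(u+u'i)/2$, with $u,u'\in\Z_2$ of equal parity. It lies in $\OO$ exactly when $u$ is even. We may therefore define
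\[
\cD(y):=\tr(2^{-k}\Delta(y))\bmod 2\qquad(y\in P_1P_2).
\]
This functional vanishes when $\Delta(y)\in\lambda^m\OO$, and it satisfies
\begin{align}
\cD(y)&=\tp(y^{(0)}+y^{(1)})&&(y\in P_l),\label{eq:D1}\\
\cD(y)+\cD(\overline y)&=\lambda^{2-m}\Delta(y)\bmod\lambda&&(y\in P_1P_2).\label{eq:D2}
\end{align}

Define three invariant $\F_2$-valued forms on $M$ by
\begin{gather*}
b(y,y'):=\cD\big((y_1+y_2)\overline{(y_1'+y_2')}\big),\\
b_0(y,y'):=\tp\big(\Psi_1(y)\Psi_2(y')\big),\qquad e:=b+b_0.
\end{gather*}
On the four faces where $x_1$ and $x_2$ are fixed, the image of $y_1$ in $\Lambda$ depends only on $x_1$, and that of $y_2'$ only on $x_2$. Computing $\Delta$ face by face and using \eqref{eq:D2} gives
\[
b_0(y,y')=\cD(y_1\overline{y_2'})+\cD(\overline{y_1}y_2').
\]
With $\gamma(y,y'):=\cD(y_2\overline{y_1'})$, it follows that
\begin{equation}\label{eq:e}
e(y,y')=\cD(y_1\overline{y_1'})+\cD(y_2\overline{y_2'})+\gamma(y,y')+\gamma(y',y).
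\end{equation}
The forms $b$, $b_0$, and $e$ vanish if either argument lies in $I_1$. They vanish on $I_0\times I_0$ because $2h\geq m$. So they vanish on $I\times I$.

\subsection{The theta group}
Fix $l\in\{1,2\}$. Each element of $R_{\{j\neq l\}}/\lambda$ is uniquely $p+p^*(1+t_m)$, where $p$ and $p^*$ involve only the $h$ variables $t_j$ with $j\neq l,m$. Put
\[
\beta\big(p+p^*(1+t_m),\ r+r^*(1+t_m)\big):=\tp(pr^*),
\]
with $\tp$ taken in those $h$ variables. Since $(1+t_m)^2=1$, we have $\beta(a,a')+\beta(a',a)=\tp(aa')$. Multiplying both arguments by $1+t_j$ preserves $\beta$ if $j\neq m$, and transposes it if $j=m$. For $y,y'\in M$ set
\[
B(y,y'):=\sum_{l=1}^2\Big(\beta\big(y_l^{(0)},y_l'^{(0)}\big)+\beta\big(y_l^{(1)},y_l'^{(1)}\big)\Big),\qquad Q(y):=B(y,y).
\]
By \eqref{eq:rho}, an element $g\in\Gamma$ preserves $B$ if $\kappa_m(g)=0$ and transposes it otherwise. In particular, $Q$ is invariant.

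Let $\Theta:=M\times\F_2$, with group law and action
\begin{align*}
(y,a)(y',a')&:=\big(y+y',\ a+a'+B(y,y')+\gamma(y,y')\big),\\
g(y,a)&:=\big(gy,\ a+\kappa_m(g)Q(y)\big).
\end{align*}
The action is by automorphisms, since $\gamma$ is invariant and
\[
Q(y+y')+Q(y)+Q(y')=B(y,y')+B(y',y).
\]
By \eqref{eq:D1} and \eqref{eq:e}, the commutator pairing of $\Theta$ is $e$.

\begin{lemma}\label{lem:split}
The inclusion of $I$ in $M$ lifts to an equivariant homomorphism $I\to\Theta$.
\end{lemma}

\begin{proof}
On $I_1\times I_1$ the contributions of the two faces to $B$ cancel, and $\gamma=0$ since $\Delta(R)\subset\lambda^m\OO$. On $I_0\times I_0$, (F1) shows that $p$ and $r^*$ involve only monomials of degree at least $h-1$. As $2h-2>h$, we get $B=0$. Also $\gamma=0$ there, since $2h\geq m$.

Thus $I_0\times\{0\}$ and $I_1\times\{0\}$ are $\Gamma$-stable subgroups. They commute, because $e(I_0,I_1)=0$. Their product meets $\{0\}\times\F_2$ trivially: if $(y,0)(y',0)$ lies in it, with $y\in I_0$ and $y'\in I_1$, then $y=-y'\in I_1$, so the product lies in $I_1\times\{0\}$. Hence this product of subgroups maps isomorphically onto $I$.
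\end{proof}

\subsection{Local lifts}
Let $w''$ be the vector obtained from $w$ by keeping $w_2$ and replacing all other entries by $0$. Put $w':=w-w''$, and define a cocycle on $\fF$ by
\[
f:=\big((\varphi_{q(x),w'})_x,\ (\varphi_{q(x),w''})_x\big).
\]
Let $v=\pi_j^\iota$ with $j\le m$ and $\iota\in\{0,1\}$, and let $\delta_v\in A$ be the indicator of the face $x_j=\iota$. Then $f(\tau_v)$ is $(w_j\delta_v,0)$ if $j\neq2$, and is $(0,w_2\delta_v)$ if $j=2$. For $j\geq3$ we have $w_j\delta_v\in R$, because $\lambda\mid w_j$. On the other generators $f$ is constant in $x$. Hence $f$ takes values in $M$. Comparing values on generators also shows that $\Psi_2f=\psi$, the cocycle in \eqref{eq:psi}.

\begin{lemma}\label{lem:lifts}
For each $v\in S$ there is a cocycle $f_v:D_v\to M$ with the following properties.
\begin{itemize}
\item[(a)] $f\equiv f_v$ modulo $I$ on $\fF_v$.
\item[(b)] At each $x$, the sum of the two components of $f_v$ lies in $Z_v(q(x))$.
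\item[(c)] $f_v$ lifts to a cocycle with values in $\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to check (a) on generators. For odd $v$, the unramified quotient of $D_v$ is free pro-$2$ on $\sigma_v$. So an unramified cocycle may take any prescribed value on $\sigma_v$ in a pro-$2$ group on which $\tau_v$ acts trivially.

\emph{Case 1: $v\in\Sigma$, or $v=\pi_j$ with $j>m$.} By Lemma~\ref{lem:colour}(i), the character $\rho_{q(x)}|_{G_v}$ is independent of $x$. Moreover, on each generator of $\fF_v$, both components of $f$ are constant in $x$ modulo $\lambda^h$. Since $M_{q(x)}w\equiv0$, their sum is congruent modulo $\lambda^h$ to some $z_v\in Z_v(q(0))$. Put $f_v:=(z_v,0)$, with values in the constant functions. Then (a) and (b) hold. The forms $B$ and $\gamma$ vanish on $\OO\oplus0$, so $(f_v,0)$ is a lift to $\Theta$.

\emph{Case 2: $v$ divides none of the $2q(x)$.} Here $\tau_v$ acts trivially on $\Theta$, and $f(\tau_v)=0$. Take $f_v:=f|_{\fF_v}$. It is unramified, and all three properties hold.

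\emph{Case 3: $v=\pi_j^\iota$ with $j\leq m$.} Put $c:=(c_{q(x)})_x$. On the face $x_j=\iota$, the character $\rho_{q(x)}|_{G_v}$ is independent of $x$. So $\delta_vc$ takes values in $\OO\delta_v$ on $D_v$. Define a cocycle $D_v\to M$ by
\[
p_v:=\begin{cases}(w_1\delta_vc,\,0)&\text{if } j=1,\\ (0,\,w_2\delta_vc)&\text{if } j=2,\\ (w_jc,\,0)&\text{if } j\geq3.\end{cases}
\]
For $j\geq3$ it is the coboundary of $(w_j/(i-1),0)\in M$. In each case $p_v(\tau_v)=f(\tau_v)$.

Write
\begin{equation}\label{eq:flat}
f(\sigma_v)-p_v(\sigma_v)=y^\flat+y^\sharp,
\end{equation}
where $y^\flat\in M$ is obtained from the left side by substituting $x_j=\iota$. By Lemma~\ref{lem:colour}(i), both components of $y^\flat$ are constant modulo $\lambda^h$. Their sum is $0$ modulo $\lambda^h$, since $M_{q(x)}w\equiv0$. Thus $y^\flat\in I$.

The element $y^\sharp$ lies in the submodule $M^\sharp$ of pairs vanishing on the face $x_j=\iota$, and $\tau_v$ acts trivially on $M^\sharp$. Let $u_v:D_v\to M^\sharp$ be the unramified cocycle with $u_v(\sigma_v)=y^\sharp$. Put $f_v:=p_v+u_v$. Then (a) holds. At a point of the face, the sum of the components of $f_v$ is $w_jc_{q(x)}$. Off the face it vanishes on $\tau_v$. So (b) follows from Lemma~\ref{lem:local}.

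For (c), we first show that $\tau_v$ acts trivially on the preimage of $M^\sharp$ in $\Theta$. If $j\neq m$, then $\kappa_m(\tau_v)=0$. If $j=m$, then (F2) shows that each term of $Q(y)$, for $y\in M^\sharp$, has the form $\beta(pt_m,pt_m)=\tp(p^2)$. This is zero, because $p^2\in\F_2$. Hence $u_v$ lifts to $\Theta$.

If $j\geq3$, then $f_v$ is cohomologous to $u_v$, so it lifts too. If $j\leq2$, then $p_v$ takes values in $\OO\delta_v\oplus0$ or in $0\oplus\OO\delta_v$. The forms $B$ and $\gamma$ vanish on that module, so $(p_v,0)$ is a lift of $p_v$. By \eqref{eq:e}, that module is orthogonal to $M^\sharp$ under $e$, since the supports are disjoint. The lifts of $p_v$ and $u_v$ therefore have commuting values, and their product is a cocycle lifting $f_v$.
\end{proof}

\subsection{Evaluation}

\begin{proof}[Proof of Proposition~\ref{prop:reflection}]
By Lemmas~\ref{lem:pres} and \ref{lem:lifts}(a), $f$ modulo $I$ factors through $\Gamma$. Compose $f$ with a continuous set-theoretic section $\Gamma\to\fF$ to obtain $F:G_S\to M$. Then $F$ and the $f_v$ form a datum for $(M,I)$.

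By Lemma~\ref{lem:lifts}(b), the map $y\mapsto y_1(x)+y_2(x)$ carries it to a datum defining $\CT(q(x),w)$. Moreover, $b$ is the alternating sum of the pullbacks of the forms $b_{q(x)}$. Lemmas~\ref{lem:theta}, \ref{lem:split}, and \ref{lem:lifts}(c) give $J(e)=0$. Hence
\[
\sum_x(-1)^{m-|x|}\CT(q(x),w)=J(b)=J(b_0).
\]

We claim that $\psi=\Psi_2f$ factors through $\Gamma$. By Lemma~\ref{lem:pres}, this can be checked at each $v\in S$. In Case 1, and in Case 3 with $j\leq2$, Lemma~\ref{lem:colour}(i) shows that $D_v$ acts trivially on $\Lambda$. Then $\psi|_{\fF_v}$ is a homomorphism to an elementary abelian $2$-group, and it factors through $D_v$ because the presentation is minimal.

In the other cases $\psi(\tau_v)=0$, so $\psi$ respects \eqref{eq:tame} exactly when $(\tau_v-1)\psi(\sigma_v)=0$. This is clear in Case 2. In Case 3 with $j\geq3$, \eqref{eq:flat} gives $\psi(\sigma_v)=\Psi_2(y^\flat)+\Psi_2(y^\sharp)$. The first term is a multiple of $t_3\cdots t_m$, by (F1) and the fact that $\Psi_2(I_1)=0$. The second is a multiple of $t_j$, by (F2). Both are killed by $\tau_v-1=t_j$. This proves the claim.

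It follows that $\Psi_2F=\psi$ is a cocycle, so $F\cup_{b_0}dF=0$. Taking $\epsilon=0$, we obtain
\[
J(b_0)=\sum_{v\in S}\inv_v\big(\Psi_1f_v\cup(\psi-\Psi_2f_v)\big),
\]
where $\Lambda$ is paired with itself by $\tp(aa')$.

In Case 1 we have $\Psi_1f_v=0$. The same holds in Case 3 with $j=2$, by (F2). In Case 2, and in Case 3 with $j\geq3$, both cocycles vanish on inertia. Their cup product is then inflated from $\widehat\Z$, so its invariant is zero.

There remain $v=\pi_1^0$ and $v=\pi_1^1$. Here $G_v$ acts trivially on $\Lambda$, and $\Psi_2f_v=0$ by (F2). Also $\Psi_1f_v(\tau_v)=1$ and $\psi(\tau_v)=0$. The formula for the tame Hilbert symbol gives the invariant $\frac12\tp\psi(\sigma_v)$. Adding the two terms and using \eqref{eq:psi} completes the proof.
\end{proof}

\section{Decay of the Selmer ranks}\label{sec:end}

\subsection{Endgame for the higher layers}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
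By H\"older's inequality and Proposition~\ref{prop:first}, the exceptions in Lemma~\ref{lem:typical} contribute $O(X\LL^{-1/400+\varepsilon})$ to $\Phi_{h+2}$.

Fix an admissible grid $\cX$, marked as in Lemma~\ref{lem:gov}. By Lemma~\ref{lem:colour}(ii), the colour of $q$ determines $r_{h-1}(q)$, $r_h(q)$, and whether $q$ is spread. A colour class with $r_h\leq1$ contributes nothing to $\Phi_{h+2}$. So let $\cK$ be a colour class of spread elements with $r_h\geq2$.

Choose $w$ in the common kernel of the $M_q$ modulo $\lambda^h$, with reduction modulo $\lambda$ different from $0$ and $w^c$. After replacing $w$ by $w+w^c$ if necessary, $\lambda\mid w_j$ for at least half of the small cells. Their number is at least $\ell/50\geq m$. Since the class is spread, $w_j$ is a unit for some large cell and for some small cell. We may thus order the cells so that $\cC_1$ is large, $\cC_2,\dots,\cC_m$ are small, and $w$ satisfies the hypotheses of Proposition~\ref{prop:reflection}.

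Fix $\pi_{m+1},\dots,\pi_n$. On $\cC_1\times\dots\times\cC_m$ consider the functions
\[
U:=\mathbf 1_{\cK},\qquad W:=\mathbf 1_{\cK}\exp\big(2\pi i\CT(q,w)\big),\qquad u:=(-1)^{[\pi_1,\dots,\pi_m]},
\]
where we view $\Q_2/\Z_2$ inside $\Q/\Z$. Each entry of the colour involves at most $m-1$ primes, so $U$ is a cylinder product.

The averages defining $\|W\|_\square$ and $\|uU\|_\square$ agree term by term. Indeed, a cube not contained in $\cK$ contributes $0$ to both. A cube in $\cK$ with $\pi_j^0=\pi_j^1$ for some $j$ contributes $1$ to both. The other cubes are covered by Proposition~\ref{prop:reflection}. By \eqref{eq:box} and Lemma~\ref{lem:gov},
\[
|\EE\, W|\leq\|W\|_\square=\|uU\|_\square\leq\exp\Big(-\frac{\LL^{1/4}}{2\cdot4^m}\Big)\leq\exp(-\LL^{1/5}).
\]
Summing over $\pi_{m+1},\dots,\pi_n$ and taking real parts, we get
\[
\#\{q\in\cK:\CT(q,w)=0\}\leq\tfrac12|\cK|+|\cX|\exp(-\LL^{1/5}).
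\]
By Lemma~\ref{lem:colour}(iii), every other $q\in\cK$ has $r_{h+2}(q)\leq r-1$, where $r$ is the common value of $r_{h-1}$ on $\cK$. Note that $2\leq r\leq3\ell$. The contribution of $\cK$ to $\Phi_{h+2}$ is therefore at most
\[
\frac{1+2^{-3/4}}2\cdot2^{3r/4}|\cK|+\LL^3|\cX|\exp(-\LL^{1/5}).
\]
The first term is at most $\frac45$ times the contribution of $\cK$ to $\Phi_{h-1}$. It remains to sum over the at most $\exp(\LL^{1/8})$ colours, and then over the disjoint admissible grids.
\end{proof}

\subsection{Final density computation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $j$ be the largest integer with $4j+1\leq\ell/50$. Apply Proposition~\ref{prop:decay} with $h=3,7,\dots,4j-1$. The sequence $\Phi$ is non-increasing, and $\frac1{200}\log\frac54>0.0011$. So Proposition~\ref{prop:first} gives
\[
\Phi_{4j+1}\leq(\tfrac45)^j\Phi_1+O(X\LL^{-1/500})\ll X\LL^{-1/1000}.
\]
By \eqref{eq:rj}, uniformly for $N(q_0)\leq\log X$ and odd $\omega$,
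\begin{equation}\label{eq:family}
\sum_{q\in\cF}\dim H^1_f(K,V_q)\ll X\LL^{-1/1000}.
\end{equation}

Write an arbitrary $q\neq0$ as $q_0a$, where $a$ is the product of the primary primes dividing $q$ exactly once. The odd part of $q_0$ is squarefull, so $O(Y^{1/2})$ possible values of $q_0$ have norm at most $Y$. For $N(q_0)\leq\LL/2$, apply \eqref{eq:family} with $X/N(q_0)$ in place of $X$, and use the convergence of $\sum1/N(q_0)$.

For larger $q_0$ we use Kummer theory: $r_1(q)$ is at most one more than the number of primes dividing $2q$. These $q_0$ contribute
\[
\ll\sum_{N(q_0)>\LL/2}\frac{X}{N(q_0)}\big(\ell+\log N(q_0)\big)\ll X\LL^{-1/3}.
\]
The same bound on $r_1(q)$ handles bounded $X$. Thus for all $X\geq2$ and all odd $\omega$,
\begin{equation}\label{eq:all}
\sum_{0<N(q)\leq X}\dim H^1_f(K,V_q)\ll\frac X{(\log X)^{1/1000}}.
\end{equation}
The theorem now follows from \eqref{eq:converse}.
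\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
Take $\omega=1$. By the theory of complex multiplication \cite[Chapter II]{Sil}, the rational $2$-adic Tate module of $E^{(q)}$ is isomorphic to $V_q$ over $\Q_2$. The Kummer map gives $\operatorname{rank}E^{(q)}(K)\leq2\dim H^1_f(K,V_q)$, so the first assertion follows from \eqref{eq:all}. Whenever $L(1/2,\nu_{q,1})\neq0$, the Tate--Shafarevich group is finite by Rubin's theorem \cite{Rub}.

It remains to find the torsion subgroup. All but $O(X\LL^{-1/3})$ of the $q$ are exactly divisible by two odd primes of different residue characteristics. Inertia at such a prime $\pi$ acts on the torsion points of order prime to $\pi$ through the full automorphism group $\{\pm1,\pm i\}$. Hence $i-1$ kills every $K$-rational torsion point. Its kernel is $\{O,(0,0)\}$, which completes the proof.
\end{proof}

\end{document}
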